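\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{Th}{Theorem}[section]
\newtheorem*{mTh}{Main Theorem}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fc}{\mathfrak{c}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\hgt}{ht}

\title[Birational rigidity of del Pezzo fibrations of large height]{Birational rigidity of del Pezzo fibrations of large height in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

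\begin{document}

\begin{abstract}
Birational rigidity of a del Pezzo fibration over the projective line is usually proved by a local study of its singular points and singular fibres. We give a method that needs no information about either and works over any perfect field. We prove that there is an absolute constant $C$ such that a fibration whose generic fibre is a smooth del Pezzo surface of degree at most $3$ and Picard number $1$ is birationally rigid, unless that surface has an equation with coefficients of degree at most $C$. Characteristics $2$ and $3$ are allowed. In particular, over a finite field only finitely many such fibrations, up to square birational equivalence, fail to be rigid.
\end{abstract}

\maketitle

\section{Introduction}

To classify uniruled threefolds birationally, one has to decide when two Mori fibre spaces are birational. Recall that a Mori fibre space is a contraction $\pi_Y\colon Y\to Z$ of normal projective varieties with $\dim Z<\dim Y$, such that $Y$ is $\QQ$-factorial and terminal, $-K_Y$ is relatively ample, and the relative Picard number is $1$. In dimension $3$ these are Fano varieties, conic bundles and del Pezzo fibrations. This paper concerns the last class.

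\begin{Def}[cf.\ \cite{Co00}]
Let $\pi\colon X\to B$ be a contraction. A birational map from $X$ to a Mori fibre space $Y\to Z$ is \emph{square} if it covers a birational map $B\dashrightarrow Z$ and identifies the generic fibres. We call $X/B$ \emph{birationally rigid} if every birational map from $X$ to a Mori fibre space becomes square after composition with a birational self-map of $X$.
\end{Def}

Over $\mathbb{C}$, a del Pezzo fibration over $\PP^1$ can be rigid only if its degree is at most $3$. The basic result is the following.

\begin{Th}[Pukhlikov \cite{Pu}]
A smooth complex del Pezzo fibration $X\to\PP^1$ of degree at most $3$, general if the degree is $3$, is birationally rigid provided that $K_X^2$ lies outside the interior of the Mori cone.
\end{Th}

Many fibrations have no smooth Mori model, and this theorem has been extended one class of singularities at a time. In degree $2$, Krylov \cite{Kr} and Abban and Krylov \cite{AK} allowed $\frac12(1,1,1)$-points, under assumptions on the fibres through them. In degree $1$, Okada \cite{Ok} treated certain fibrations with quotient singularities, and Krylov, Okada, Paemurru and Park \cite{KOPP} allowed $cA_1$-points. All of this is in characteristic zero. In positive characteristic the birational geometry of the generic fibre is treated in \cite{BFSZ}, but that concerns only maps which preserve the fibration.

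Throughout, $k$ is a perfect field, $K=k(t)$, and $S$ is a smooth del Pezzo surface over $K$ of degree $d\leqslant3$ and Picard number $1$. Its anticanonical ring presents $S$ as a cubic in $\PP^3$, a quartic in $\PP(1,1,1,2)$ or a sextic in $\PP(1,1,2,3)$. The \emph{height} $\hgt(S)$ is the least $h$ such that, in suitable coordinates, the coefficients of this equation are polynomials in $t$ of degree at most $h$.

\begin{mTh}
There is an absolute constant $C$ with the following property. Let $k$ be a perfect field, and let $\pi\colon X\to\PP^1_k$ be a morphism from a normal projective threefold whose generic fibre $S$ is a smooth del Pezzo surface of degree at most $3$ and Picard number $1$. If $\hgt(S)>C$, then $X/\PP^1$ is birationally rigid, and $X$ is not birational to any Fano threefold with canonical singularities. In particular, $X$ is irrational.
\end{mTh}

\paragraph{\bf Conditions in the Main Theorem}
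Nothing is assumed about the singularities of $X$ or about its closed fibres. We comment on the two remaining hypotheses.

\noindent{\it Smoothness of $S$}: for a Mori fibre space this is automatic in characteristic $0$ or greater than $7$ \cite{BT}. We do not treat regular generic fibres which are not smooth.

\noindent{\it The height}: some bound is needed, because a general pencil of cubic surfaces has height $1$ and rational total space. The proof is effective, but we have not optimised $C$, and we do not classify the exceptions. So the theorem does not replace the results above for fibrations of small height.

Over $\mathbb{C}$, an ineffective form of the rigidity statement can also be extracted from the Sarkisov program and the boundedness of canonical Fano threefolds; see \cite{SC,KMMT}, and see \cite{Ji} for boundedness in large characteristic. That route needs the minimal model program for threefolds, which is available in characteristic at least $5$ (see \cite{HW}). Our proof uses neither that program, nor boundedness of Fano varieties, nor Kodaira-type vanishing for threefolds. Its main gain is that it covers all characteristics with a single constant.

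\subsection*{Method of the proof}
The Noether--Fano method attaches to a non-rigid fibration a mobile linear system and one valuation over each point of $\PP^1$. The usual next step is to exclude the centres of these valuations on $X$. Instead, we extend the base until $S$ becomes a blow up of the plane. The valuations then define a $\PP^2$-bundle on which each centre is either a fibre or a curve of degree at least $2$. For such centres the quadratic inequality on the self-intersection of the system has room to spare. This bounds both the blown up points and the valuations. Finally, a conductor computation bounds the ramification of the base extension, including its wild part.

Several ingredients are borrowed. The untwisting on $S$ is due to Segre and Manin \cite{Ma}. Comparing the vertical part of the self-intersection with a sum of local excesses is Pukhlikov's method of supermaximal singularities \cite{Pu}, as used in \cite{Co00,AK}. Changing a model by changing a lattice of coordinates comes from \cite{Co96,Ko}, and the positivity of the height of a semistable cycle is a simple case of the principle of \cite{CH}.

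\subsection{Consequences}
One part of the proof gives a small explicit bound. If $\lambda$ is a function on a finite cover $B\to\PP^1_{\bar k}$, its height is $\deg(\lambda)/\deg(B/\PP^1)$.

\begin{Prop}\label{explicit}
If $X/\PP^1$ is not birationally rigid, then $S_{\overline K}$ is the blow up of $\PP^2$ at the four standard points and at $5-d$ further points whose affine coordinates have height at most $216$.
\end{Prop}

\begin{Cor}\label{finite}
There is an absolute constant $N$ such that $X/\PP^1$ is birationally rigid whenever $S$ has bad reduction at more than $N$ geometric points of $\PP^1$. If $k$ is finite, then $X/\PP^1$ is birationally rigid for all but finitely many isomorphism classes of $S$.
\end{Cor}

\begin{Cor}\label{frob}
Let $k$ be algebraically closed of characteristic $p>0$, and let $f,g$ be general cubic forms in four variables. For large powers $q$ of $p$, the threefolds $f+t^qg=0$ are birationally rigid and pairwise non-birational. Their function fields are purely inseparable extensions of $k(\PP^3)$.
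\end{Cor}

These statements are proved in the Appendix.

\paragraph{\bf Convention}
The symbols $\equiv$ and $\sim_\QQ$ denote numerical and $\QQ$-linear equivalence. ``Almost all'' means all but finitely many. A \emph{line} on a del Pezzo surface is a $(-1)$-curve.

\section{Preliminary results: valuations and relative forms}

In this section $k$ is algebraically closed. Let $B$ be a smooth curve, and let $F$ be the function field of a smooth geometrically integral surface over $k(B)$.

\begin{Def}
A \emph{valuation over} $b\in B$ is a positive rational multiple $v$ of $\ord_E$, where $E$ is a component of the fibre over $b$ of a normal model $W\to B$ of $F$. Let $\eta$ generate $\omega_{W/B}$ at the generic point of $E$. For $\theta\in(\Omega^2_{F/k(B)})^{\otimes m}$ and $m\in\ZZ$ we put $v(\theta)=v(\theta/\eta^m)$.
\end{Def}

Let $B'\to B$ be a finite cover of smooth curves, possibly inseparable, and let $b'$ lie over $b$. The ring
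\[
\fo=\OO_{W,E}\otimes_{\OO_{B,b}}\OO_{B',b'}
\]
is a one-dimensional local domain. Its normalisation $\tilde\fo$ is a semilocal principal ideal domain, whose maximal ideals correspond to the extensions of $v$ over $b'$. Let $\fc=\{f\in\tilde\fo\mid f\tilde\fo\subset\fo\}$ be the conductor.

\begin{Lemma}\label{basechange}
For each extension $v'$ of $v$ over $b'$ and each nonzero $\theta\in\Omega^2_{F/k(B)}$ we have $v(\theta)=v'(\theta)+v'(\fc)$, where $v'(\theta)$ is computed relative to $B'$.
\end{Lemma}
\begin{proof}
Near the generic point of $E$, the morphism $W\to B$ is a flat morphism of smooth varieties. Its relative dualising sheaf commutes with base change, so that of $\fo$ is $\fo\eta$. By duality for a finite morphism, that of $\tilde\fo$ is $\operatorname{Hom}_\fo(\tilde\fo,\fo\eta)=\fc\eta$.
\end{proof}

\begin{Th}[Reduced fibre theorem, \cite{Ep,St}]\label{reduced}
For a normal model $W\to B$ of $F$, there is a finite cover $B'\to B$ of smooth curves such that every fibre component of the normalisation of $W\times_BB'$ has multiplicity $1$.
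\end{Th}

\begin{Lemma}\label{chain}
Let $W\to B$ be a smooth morphism with fibre $W_b$ over $b$. Let $E$ be a divisor over $W$ with $\ord_E(W_b)=1$, whose centre is a curve $\Gamma$, and let $A$ be its discrepancy. For effective divisors $D_1,D_2$ without common components,
\[
\ord_E(D_1)\leqslant A\mult_\Gamma D_1,\qquad
\mult_\Gamma(D_1\cdot D_2)\geqslant\frac{\ord_E(D_1)\ord_E(D_2)}{A}.
\]
\end{Lemma}
\begin{proof}
Localise at the generic point of $\Gamma$, and blow up the centre of $E$ repeatedly until $E$ appears. Since $\ord_E(W_b)=1$, each centre after the first lies on just one component of the total transform of $W_b$. This component is the latest exceptional divisor, and $\ord_E$ takes the value $1$ on it. So there are exactly $A$ blow ups, and $\ord_E(D_i)=\sum_j\nu_{ij}$, where $\nu_{i1}\geqslant\dots\geqslant\nu_{iA}$ are the successive multiplicities of $D_i$. This gives the first inequality. Noether's formula gives $\mult_\Gamma(D_1\cdot D_2)\geqslant\sum_j\nu_{1j}\nu_{2j}$, and Chebyshev's sum inequality gives the second.
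\end{proof}

\begin{Lemma}\label{weighted}
Let $f_1,f_2$ be coprime polynomials in $x,y$ over a field, with intersection multiplicity $I$ at the origin. Let $\alpha,\beta\geqslant0$ and $r>0$ be rational. If every monomial $x^iy^j$ of $f_1$ and $f_2$ satisfies $i\alpha+j\beta\geqslant r$, then $r^2\leqslant\alpha\beta I$.
\end{Lemma}
\begin{proof}
Coprimality forces $\alpha\beta\neq0$. Rescale so that $\alpha,\beta$ are integers. The substitution $(x,y)\mapsto(x^\alpha,y^\beta)$ is flat of degree $\alpha\beta$, and it turns both curves into curves of multiplicity at least $r$.
\end{proof}

\section{Rigidity of del Pezzo fibrations}\label{NF}

\subsection{The Noether--Fano method}
Let $X\to\PP^1$ be as in the Main Theorem, with no assumption on the height. Let $\chi\colon X\dashrightarrow Y$ be birational, where $\pi_Y\colon Y\to Z$ is a Mori fibre space, or $Y$ is a canonical Fano threefold and $Z$ is a point. Choose a very ample divisor
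\[
H\sim-n'K_Y+\pi_Y^*H_Z,
\]
with $n'>0$ and $H_Z$ very ample (zero if $Z$ is a point). Since $\Pic S=\ZZ K_S$, the map $\chi$ identifies $H^0(Y,H)$ with a $k$-subspace $M\subset H^0(S,\omega_S^{-n})$ without fixed components, for some $n>0$.

For a prime divisor $E$ on a normal projective model $W$ of $k(X)$, put
\[
\delta(E)=-\frac1n\min_{s\in M}\ord_E\big(s\cdot(dt)^{-n}\big),
\]
where $s\cdot(dt)^{-n}$ is viewed as a rational section of $\omega_W^{-n}$. If $\HH_W$ is the proper transform of $|H|$, then
\[
\Delta_W:=\sum_{E\subset W}\delta(E)E\sim_\QQ K_W+\tfrac1n\HH_W.
\]

\subsection{Step 1: horizontal divisors}
Compose $\chi$ with a birational self-map of $S$ over $K$ which makes $n$ minimal. The next lemma is the Segre--Manin argument. We include it because $K$ may be imperfect; compare \cite{BFSZ}.

\begin{Lemma}\label{horizontal}
We have $\delta(E)\geqslant0$ for every $E$ which dominates $\PP^1$.
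\end{Lemma}
\begin{proof}
Such an $E$ is reached by blowing up closed points of regular surfaces over $K$, starting from $S$, and $\delta(E)$ is its discrepancy for $(S,\frac1nM)$. Multiplicities do not grow under blow up. So it suffices to rule out a closed point $P\in S$ with $m=\mult_PM>n$.

Let $S'$ be the blow up of such a point, with exceptional curve $e$. The proper transform $M'\equiv-nK_{S'}-(m-n)e$ is nef, so $m^2\deg P\leqslant dn^2$ and $\deg P<d$. The class $-K_{S'}+e$ is also nef, and $S'$ has Picard number $2$. Hence $-K_{S'}$ is ample, of degree $1$ or $2$. Geometrically, $S'$ is smooth or has a single $A_1$-point; the latter happens when $P$ is inseparable of degree $2$.

By \cite{De}, the anticanonical ring presents $S'$ as a double cover $w^2+qw+f=0$ of $\PP(1,1,2)$ or $\PP^2$. Let $\iota$ be the automorphism $w\mapsto-w-q$. The divisor $e+\iota e$ is a pullback, so $e+\iota e\equiv-cK_{S'}$ with $c>0$. The image of $\iota M'$ on $S$ then has class $-(n-c(m-n))K_S$. This contradicts the minimality of $n$.
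\end{proof}

\subsection{Step 2: vertical divisors}
For a closed point $p\in\PP^1$ put
\[
\delta_p=\inf_E\frac{\delta(E)}{\ord_E(\pi^*p)}\in\mathbb{R}\cup\{-\infty\},
\]
where $E$ runs through all divisors over $p$. Then $\delta_p=0$ for almost all $p$, and for almost all $p$ the fibre of $X$ attains the infimum. Indeed, a resolution of the base locus of $M$ on $S$ spreads out to a regular threefold $W$, proper over an open subset of $\PP^1$, on which $\HH_W$ is free and $\Delta_W$ is effective and horizontal.

\begin{Lemma}\label{square}
If $\sum_p\delta_p\deg p>0$, then $Z$ is a curve and $\chi$ is square.
\end{Lemma}
\begin{proof}
Let $R_m$ be the space of $g\in k(X)$ such that $\ord_E(g)+m\delta(E)\geqslant0$ for all $E$ on all models. Such a function is regular on $S$, so $R_m\subset K$. By Lemma~\ref{horizontal}, $R_m$ contains every $g\in K$ with $\ord_p(g)+m\delta_p\geqslant0$ for all $p$. So for large $m$ the ratios of elements of $R_m$ generate $K$.

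In particular $\Delta_Y\sim_\QQ(1-n'/n)K_Y+\frac1n\pi_Y^*H_Z$ is $\QQ$-effective. Restriction to the generic fibre of $\pi_Y$ gives $n\leqslant n'$. On the other hand, $Y$ is canonical, so $K_W+\frac1{n'}\HH_W$ is $\QQ$-effective on every model $W$ dominating $X$ and $Y$. Its image on $S$ is $(1-n/n')K_S$, so $n\geqslant n'$.

Thus $n=n'$ and $\Delta_Y\sim_\QQ\frac1n\pi_Y^*H_Z$. On a model dominating $Y$, the divisor $\Delta_W$ is the pullback of $\Delta_Y$ plus an effective exceptional divisor. Hence $R_m=H^0(Y,m\Delta_Y)$ for sufficiently divisible $m$. Comparing ratios gives $k(Z)=K$.

So $Y\to Z$ is a Mori fibre space over $\PP^1$. On its generic fibre $Y_\eta$, the divisor $\Delta_Y$ is effective and $\QQ$-linearly trivial, hence zero. As $Y$ is terminal, $\delta(E)>0$ for every horizontal $E$ which is exceptional over $Y$. Curves on $S$ have $\delta=0$, so $\chi$ contracts none of them. By Zariski's main theorem $Y_\eta\dashrightarrow S$ is a morphism. It is an isomorphism because $Y_\eta$ has Picard number $1$.
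\end{proof}

\begin{Prop}\label{data}
Suppose that the conclusion of the Main Theorem fails for $X$, and let $\varepsilon>0$. After replacing $k$ by $\bar k$, there are sections $s_1,s_2\in H^0(S,\omega_S^{-n})$ without common components, valuations $v_p$ over the points $p\in\PP^1$ with $v_p|_K=\ord_p$, and rational numbers $a_p$, such that
\begin{equation}\label{hyp}
v_p(s_1),\ v_p(s_2)\geqslant-na_p\qquad\text{and}\qquad\sum_pa_p\leqslant2+\varepsilon.
\end{equation}
For almost all $p$, we have $a_p=0$ and $v_p$ is the order along the fibre of $X$.
\end{Prop}
\begin{proof}
By Lemma~\ref{square}, some $\chi$ has $\sum\delta_p\deg p\leqslant0$. The extension $\bar k/k$ is separable, so it does not change orders of functions or forms. We can therefore choose divisors $E_p$ over the geometric points $p$, almost all of them fibres of $X$, such that $\sum\delta(E_p)/\ord_{E_p}(\pi^*p)\leqslant\varepsilon$. Put
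\[
v_p=\frac{\ord_{E_p}}{\ord_{E_p}(\pi^*p)},\qquad a_p=\frac{\delta(E_p)}{\ord_{E_p}(\pi^*p)}-\ord_p(dt),
\]
and take two general elements $s_1,s_2$ of $M\otimes\bar k$.
\end{proof}

Until the last step of the proof, $k$ is algebraically closed and the data of Proposition~\ref{data} are fixed, with $\varepsilon\leqslant1$.

\section{A plane model of the generic fibre}\label{plane}

A birational morphism $S_{\overline K}\to\PP^2$ contracts $9-d$ lines to points $P_1,\dots,P_{9-d}$, no three of them collinear. The sections $s_1,s_2$ become plane curves of degree $3n$ without common components. Write their intersection cycle as $n^2\sum_Qm_QQ$, so that $\sum m_Q=9$.

\begin{Lemma}\label{mass}
The morphism can be chosen so that $m_{P_i}\geqslant1$ for all $i$, $m_Q\leqslant3$ for all $Q$, and $\sum_{Q\in\Lambda}m_Q\leqslant5$ for every line $\Lambda\subset\PP^2$.
\end{Lemma}
\begin{proof}
Write the intersection cycle on $S_{\overline K}$ as $n^2\sum e_QQ$, so that $\sum e_Q=d$. For a line $\ell$ on $S_{\overline K}$ put $e(\ell)=\sum_{Q\in\ell}e_Q$. Contracting $\ell$ raises the total intersection number by $n^2$ and changes nothing away from $\ell$. So the image of $\ell$ has $m_Q=1+e(\ell)$, while $m_Q=e_Q$ away from the points $P_i$. All the assertions follow, provided that no contracted line has $e(\ell)>2$.

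Such lines exist only if $d=3$. Any two of them meet, because $\sum e_Q=3$. A smooth cubic surface has at most three pairwise meeting lines. It has $72$ sets of six disjoint lines, and each line belongs to $16$ of them. Since $3\cdot16<72$, one of these sets is suitable.
\end{proof}

Fix such a morphism. Choose homogeneous coordinates $X_1,X_2,X_3$ in which $P_1,P_2,P_3$ are the coordinate points and $P_4=(1:1:1)$, and put $x=X_1/X_3$, $y=X_2/X_3$. All of this is defined over any extension of $K$ over which the lines of $S$ are defined.

\section{Construction of the adapted bundle}

Let $K'=k(B)$ be a finite extension of $K$ over which the lines of $S$ are defined, with $B$ smooth and projective, and put
\[
a=[K':K]\sum_pa_p.
\]
For each $b\in B$, lying over $p$ with ramification index $e_b$, choose \emph{any} extension $w_b$ of $e_bv_p$ over $b$. Thus $w_b|_{K'}=\ord_b$. Let $c_b=w_b(\fc)\geqslant0$ be the value of the conductor. For $g\in K'(x,y)$, let $\ord_b(g)$ be its order along the fibre over $b$ of $\PP^2\times B$. For almost all $b$ we have $w_b=\ord_b$ and $c_b=0$.

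\begin{Th}\label{bundle}
With this notation the following hold.
\begin{enumerate}[(i)]
\item $\sum_bc_b\leqslant a$.
\item For $i\geqslant5$, the functions $x(P_i)$ and $y(P_i)$ on $B$ have degree at most $108a$.
\item If $g$ is a ratio of nonzero forms of degree $m$ in $X_1,X_2,X_3$ over $K'$, then $\sum_b|w_b(g)-\ord_b(g)|\leqslant434ma$.
\end{enumerate}
\end{Th}

The proof occupies the rest of this section. Put $a'_b=e_ba_p-c_b$ and $a'=\sum a'_b=a-\sum c_b$. By Lemma~\ref{basechange} and \eqref{hyp},
\begin{equation}\label{hyp2}
w_b(s_1),\ w_b(s_2)\geqslant-na'_b.
\end{equation}
It is enough to prove that $a'\geqslant0$, and that (ii) and (iii) hold with $a'$ in place of $a$.

For these statements we may pass to a further finite cover of $B$. Indeed, extend the valuations, and multiply them and the numbers $a'_b$ by the ramification indices. Then \eqref{hyp2} persists by Lemma~\ref{basechange}, and both sides of each desired inequality are multiplied by the degree of the cover. So we may assume that all points $Q$ with $m_Q>0$ are defined over $K'$. By Theorem~\ref{reduced}, we may also assume that each $w_b$ has value group $\ZZ$.

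\subsection{The bundle}
Let $V$ be the $K'$-span of $1,x,y$, and put
\[
\VV_b=\{f\in V\mid w_b(f)\geqslant0\}.
\]
This is an $\OO_{B,b}$-lattice. Indeed, $w_b$ is the order along a reduced fibre component, so it remains a valuation after completing $K'$ at $b$, and all norms on a finite-dimensional space over a complete field are equivalent. Almost all $\VV_b$ are spanned by $1,x,y$. So the lattices are the stalks of a vector bundle $\VV$ on $B$. Let
\[
W=\operatorname{Proj}\operatorname{Sym}\VV\to B.
\]

As $w_b$ takes integer values, $\VV_b\otimes k(b)$ embeds in the residue field of $w_b$. Hence \emph{the centre of $w_b$ lies on no line of the plane $W_b$}. It is either $W_b$ itself or a curve of degree at least $2$. Let $A_b$ be the discrepancy of $w_b$ over $W$; it is zero exactly in the first case. If $D$ is an effective divisor of degree $m$ on the fibres which does not contain $W_b$, then Lemma~\ref{chain} gives
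\begin{equation}\label{izumi}
0\leqslant w_b(D)\leqslant\tfrac m2A_b.
\end{equation}

Put $\xi=-\frac13K_{W/B}$, so that $\xi^3=0$ and $\xi^2\cdot W_b=1$. A point $Q\in\PP^2(K')$ gives a section of $W$, and a line subbundle $L_Q\subset\VV^\vee$. Put
\[
h(Q)=\xi\cdot Q=-\deg L_Q-\tfrac13\deg\VV.
\]
For three non-collinear points,
\begin{equation}\label{det}
h(Q)+h(Q')+h(Q'')=\operatorname{length}\big(\VV^\vee/(L_Q\oplus L_{Q'}\oplus L_{Q''})\big)\geqslant0.
\end{equation}

\subsection{The self-intersection}
View $s_1,s_2$ as rational sections of $\omega_{W/B}^{-n}$. Let $k_b$ be the smaller of their orders along $W_b$, and put $D_i=\operatorname{div}(s_i)-\sum k_bW_b$. These are effective divisors without common components, and
\[
D_i\equiv n(3\xi+lW_b),\qquad l=-\tfrac1n\sum k_b.
\]
Put $\mu_b=\frac1n\min_iw_b(D_i)$. Since $w_b(s_i)=w_b(D_i)+k_b-nA_b$, the inequalities \eqref{hyp2} give
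\begin{equation}\label{l}
l\leqslant a'+\sum_b(\mu_b-A_b).
\end{equation}
One of the $D_i$ does not contain $W_b$, so $\mu_b\leqslant\frac32A_b$ by \eqref{izumi}.

Let $z_b$ be the degree of the part of the cycle $\frac1{n^2}D_1\cdot D_2$ which lies in $W_b$. If $A_b>0$, the centre of $w_b$ has degree at least $2$, and Lemma~\ref{chain} gives
\[
z_b\geqslant\frac{2\mu_b^2}{A_b}=6(\mu_b-A_b)+\frac32A_b+\frac2{A_b}\Big(\mu_b-\frac32A_b\Big)^2.
\]
If $A_b=0$ then $\mu_b=0$. So $z_b\geqslant6(\mu_b-A_b)+\frac32A_b$ for every $b$.

Put $T=\sum m_Qh(Q)$. Intersecting $\frac1{n^2}D_1\cdot D_2$ with $\xi$ gives $6l=T+\sum z_b$. Together with \eqref{l}, this yields the main inequality
\begin{equation}\label{main}
T+\tfrac32\sum_bA_b\leqslant6a'.
\end{equation}

\subsection{The horizontal part}
Among the points with $m_Q>0$, let $Q_0$ minimise $h$. Let $Q_1$ minimise $h$ among the remaining ones, and let $Q_2$ minimise $h$ among those off the line $Q_0Q_1$. Write $h_i=h(Q_i)$ and $s=h_0+h_1+h_2$, so that $h_0\leqslant h_1\leqslant h_2$. By Lemma~\ref{mass} and \eqref{det},
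\[
T\geqslant9h_0+6(h_1-h_0)+3(h_2-h_1)=3s\geqslant0.
\]
So \eqref{main} shows that $a'\geqslant0$, which proves (i). Also $l\leqslant a'+\frac12\sum A_b\leqslant3a'-\frac13T$, and therefore
\begin{equation}\label{bounds}
\sum A_b\leqslant4a',\qquad T\leqslant6a',\qquad l\leqslant s+l\leqslant3a'.
\end{equation}

\begin{Lemma}\label{triples}
For distinct $i,j,m$ we have $h(P_i)+h(P_j)+h(P_m)\leqslant54a'$.
\end{Lemma}
\begin{proof}
We first show that $h_0\geqslant-8a'$. Put $\alpha=h_1-h_0$, $\beta=h_2-h_0$ and $r=-3h_0-l$, so that $\alpha+\beta=s+l+r$. Pull back the equations of $D_1,D_2$ along $L_{Q_0}\oplus L_{Q_1}\oplus L_{Q_2}\to\VV^\vee$. The coefficient of the monomial with exponents $(i_0,i_1,i_2)$, where $i_0+i_1+i_2=3n$, is a section of a line bundle of degree
\[
nl+i_0h_0+i_1h_1+i_2h_2=i_1\alpha+i_2\beta-nr.
\]
So only monomials with $i_1\alpha+i_2\beta\geqslant nr$ occur. If $r>0$, then Lemma~\ref{weighted} at $Q_0$ gives
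\[
r^2\leqslant m_{Q_0}\alpha\beta\leqslant\tfrac34(\alpha+\beta)^2.
\]
Hence $r\leqslant\frac78(s+l+r)$, that is, $r\leqslant7(s+l)$. In all cases $r\leqslant21a'$, and $-3h_0=r+l\leqslant24a'$.

The sum $\sum m_Q(h(Q)+8a')=T+72a'\leqslant78a'$ therefore has non-negative terms. Since $m_{P_i}\geqslant1$ for all $i$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bundle} (ii) and (iii)]
At a point $b$, represent each $P_i$ by a generator of $L_{P_i}$, and write $[ijm]$ for the determinant of three such vectors in a basis of $\VV_b^\vee$. By \eqref{det} and Lemma~\ref{triples}, $\sum_b\ord_b[ijm]\leqslant54a'$. Up to a common factor,
\[
X_1=\frac{[\bullet23]}{[423]},\qquad X_2=\frac{[1\bullet3]}{[143]},\qquad X_3=\frac{[12\bullet]}{[124]}.
\]
Thus $x(P_i)$ and $y(P_i)$ are ratios of products of two determinants, which gives (ii).

Let $d_b$ be the sum of the orders at $b$ of the four determinants formed from $P_1,\dots,P_4$, so that $\sum d_b\leqslant216a'$. If $u$ is a local parameter at $b$, the lattice spanned by the three displayed forms lies between $u^{d_b}\VV_b$ and $u^{-d_b}\VV_b$. Hence $\ord_b(g)$ differs from the order of $g$ along $W_b$ by at most $2md_b$. By \eqref{izumi}, the latter differs from $w_b(g)$ by at most $\frac m2A_b$. Summing over $b$ and using \eqref{bounds} gives (iii).
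\end{proof}

\section{Ramification of the splitting field}

Now let $K'=k(B)$ be the smallest extension of $K$ over which all lines of $S$ are defined. It is Galois \cite{Cb}, and its group $G$ embeds in the Weyl group of $E_8$. In particular $a\leqslant3|G|$ is bounded.

Here and below, \emph{bounded} means bounded by an absolute constant. A function on $B$ is called bounded if its degree is. An element of $K'(x,y)$ is called bounded if it is a ratio of polynomials of bounded degree with bounded coefficients. This property survives a bounded number of field operations and partial derivatives. If $g\ne0$ is bounded, then so is $\sum_b|\ord_b(g)|$. By Theorem~\ref{bundle}, the sums
\begin{equation}\label{sums}
\sum_b\max_{w_b}|w_b(g)|\qquad\text{and}\qquad\sum_b\max_{w_b}w_b(\fc)
\end{equation}
are then bounded. The maxima are taken over all extensions $w_b$, which is allowed because that theorem holds for every choice of them.

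The group $G$ acts on $K'(S)=K'(x,y)$.

\begin{Lemma}\label{conj}
For $\sigma\in G$, the functions $\sigma x$ and $\sigma y$ are bounded.
\end{Lemma}
\begin{proof}
The image in $\PP^2$ of a line of $S$ is a point, or is the unique curve of a given degree at most $6$ with given multiplicities at the $P_i$. By Theorem~\ref{bundle}(ii) and Cramer's rule, such a curve has an equation with bounded coefficients.

The function $x$ defines a conic bundle on $S_{K'}$ whose fibres over $0,1,\infty$ are pairs of lines. So the same is true of $\sigma x$. The images in $\PP^2$ of these three fibres of $\sigma x$ have equations $f_0,f_1,f_\infty$ of the same bounded degree, with bounded coefficients. They satisfy a unique relation $f_1=\lambda_0f_0-\lambda_\infty f_\infty$, whose coefficients are again bounded, and $\sigma x=\lambda_0f_0/(\lambda_\infty f_\infty)$. The same argument applies to $y$.
\end{proof}

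\begin{Prop}\label{genus}
The genus of $B$ is bounded.
\end{Prop}
\begin{proof}
For $\sigma\neq1$ and a point $b$ fixed by $\sigma$, with local parameter $u$, put $i_b(\sigma)=\ord_b(\sigma u-u)$. By the Hurwitz formula and Hilbert's formula for the different,
\[
2g(B)-2=-2|G|+\sum_{\sigma\neq1}\ \sum_{\sigma b=b}i_b(\sigma).
\]
So it suffices to bound the inner sum for each $\sigma$.

If $\sigma$ fixed $x$, $y$ and the coordinates of all the $P_i$, it would preserve each contracted line. It would then act trivially on the Picard group, so that $\sigma=1$. Hence one of these functions, say $g$, has $g'=\sigma g-g\neq0$. Both $g$ and $g'$ are bounded, by Theorem~\ref{bundle}(ii) and Lemma~\ref{conj}.

Fix $b$ with $\sigma b=b$, lying over $p$, and consider the rings $\fo\subset\tilde\fo$ attached to $v_p$ and $b$. Put $\kappa=\max|w_b(g)|$ and $c=\max w_b(\fc)$. Since $\tilde\fo$ is a semilocal principal ideal domain, it has an element $\theta$ with $w_b(\theta)=w_b(\fc)+|w_b(g)|$ for every extension $w_b$. Then $\theta$ and $\theta g$ lie in $\fc\subset\fo$.

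The automorphism $\sigma$ acts on $\fo$ through the factor $\OO_{B,b}$, so it acts trivially modulo $u^{i_b(\sigma)}$. Apply any extension $w_b$ to the identity
\[
\sigma(\theta)\,g'=\big(\sigma(\theta g)-\theta g\big)-(\sigma\theta-\theta)\,g.
\]
The right side has value at least $i_b(\sigma)-\kappa$. Also $w_b(\sigma\theta)\leqslant c+\kappa$, because $w_b\circ\sigma$ is another extension over $b$. Therefore
\[
i_b(\sigma)\leqslant w_b(g')+c+2\kappa.
\]
The sum of the right side over $b$ is bounded by \eqref{sums}.
\end{proof}

\paragraph{\bf End of the proof of the Main Theorem}
We return to the original perfect field $k$. Suppose that the conclusion of the Main Theorem fails for $X$. We must bound $\hgt(S)$.

Let $K_1/K$ be the splitting field of the lines of $S$. It is Galois of bounded degree, and $K_1\bar k$ is the field $K'$ above. The coordinates $x,y$ and the points $P_i$ are defined over $K_1$. Let $\varphi\colon B_1\to\PP^1$ be the corresponding cover. Its geometric components have genus $g(B)$, so the bundle $\varphi_*\OO_{B_1}\otimes\OO(2g(B))$ has no $H^1$. Its twist by $\OO(1)$ is therefore globally generated. By Proposition~\ref{genus}, $K_1$ has a $K$-basis $(\beta_i)$ consisting of bounded elements.

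For $m=1,2,3$, the space $H^0(S_{K_1},\omega^{-m})$ consists of the forms $f\cdot(dx\wedge dy)^{-m}$, where $f$ defines a plane curve of degree $3m$ with multiplicity at least $m$ at each $P_i$. So it has a basis given by bounded polynomials $f_j$. The traces
\[
\operatorname{Tr}_{K_1/K}\big(\beta_if_j\cdot(dx\wedge dy)^{-m}\big)
\]
span $H^0(S,\omega_S^{-m})$ over $K$. The proof of Lemma~\ref{conj} applies to every element of $\operatorname{Gal}(K_1/K)$. Hence each trace is a bounded function times $(dx\wedge dy)^{-m}$.

Choose the four generators of the anticanonical ring of $S$ among these traces. The coefficients of the relation between them, which has degree at most $6$, form the unique solution up to scale of a linear system of bounded size with bounded entries. By Cramer's rule, their ratios are bounded elements of $K$. Clearing denominators gives an equation of $S$ whose coefficients are polynomials of bounded degree. This proves the Main Theorem.\hfill$\square$

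\appendix
\section{Proofs of the consequences}

\begin{proof}[Proof of Proposition~\ref{explicit}]
For each $\varepsilon>0$, Theorem~\ref{bundle}(ii) gives a plane model in which the coordinates have height at most $108(2+\varepsilon)$. There are only finitely many ordered sets of $9-d$ disjoint lines, so one of them works for all $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{finite}]
In each of the three degrees, the equations which do not define a smooth del Pezzo surface form a closed subset of an affine space over $\ZZ$. Fix polynomials which cut it out. If $\hgt(S)\leqslant C$, then one of them, evaluated on a suitable equation of $S$, is a nonzero polynomial in $t$ of bounded degree. The surface $S$ has good reduction away from its roots and $\infty$. For the second statement, a finite field admits only finitely many equations with coefficients of degree at most $C$.
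\end{proof}

\begin{proof}[Proof of Corollary~\ref{frob}]
Let $S_q$ be the cubic surface $f+t^qg=0$ over $K$. The total space of $S_1$ is the blow up of $\PP^3$ along a smooth irreducible curve, so $S_1$ has Picard number $1$. The surface $S_q$ is a purely inseparable base change of $S_1$, so it has Picard number $1$ too. This also gives the statement on function fields.

Since the pencil is general, some rational invariant $j$ of cubic surfaces is defined and non-constant on it. Then $\deg j(S_q)=q\deg j(S_1)$, while $\deg j(S_q)$ is at most a fixed multiple of $\hgt(S_q)$. So the Main Theorem applies to a normal projective model of $S_q$ for large $q$.

Finally, consider a birational map between two such threefolds $X$ and $X'$. These need not be Mori fibre spaces, so we check directly that it preserves the fibrations. Let $M'=H^0(\PP^3,\OO(1))$ be the system of plane sections on $X'$, and let $M\subset H^0(S,\omega_S^{-n})$ be its transform on $X$, untwisted as in Step~1 of Section~\ref{NF}. The proof of Proposition~\ref{data} and the arguments after it use only that $M$ has no fixed components and that $\sum\delta_p\leqslant0$. As $\hgt(S)>C$, we conclude that $\sum\delta_p>0$. As in Lemma~\ref{square}, the spaces $R_m$ attached to $K_W+\frac1n\HH_W$ are then nonzero for large $m$, and their ratios generate the base field of $X$. Restriction to the generic fibre of $X'$ forces $n=1$. The same spaces, computed on $X'$, consist of functions constant on its generic fibre, up to a common factor. So the two base fields coincide.

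The generic fibres are therefore birational over this field. Birational smooth cubic surfaces of Picard number $1$ are isomorphic: untwist the anticanonical system of one on the other as in Lemma~\ref{horizontal}, and argue on the generic fibres as in Lemma~\ref{square}. Hence $\deg j$ takes the same value on both, and the two exponents $q$ are equal.
\end{proof}

\end{document}
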